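\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate[1]{label=(\arabic*)}

\newcommand{\defnword}[1]{\textbf{#1}}

\numberwithin{equation}{subsection}
\newtheorem{introthm}{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\cg}{\operatorname{cg}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Connecting gonality in characteristic $p$]{Curves on Lang covers and connecting gonality in characteristic $p$}
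\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use pullbacks of the Lang isogeny to show that, in every positive characteristic, each bounded non-decreasing sequence of positive integers is the sequence of connecting gonalities of a normal projective variety. In particular, for every $m\geq 2$ there is such a variety in which $m$ general points lie on a rational curve, while $m+1$ general points do not.
\end{abstract}

\maketitle

\section*{Introduction}

For a variety $X$ and an integer $m\geq 2$, let $\cg_m(X)$ be the least gonality of an irreducible curve through $m$ general points of $X$. These birational invariants were introduced over $\mathbb{C}$, for $m=2$ in~\cite{BDELU} and for all $m$ by Chen, Lazarsfeld and Moretti~\cite{CLM}. We determine which sequences they can form in positive characteristic.

\begin{introthm}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $(d_m)_{m\geq 2}$ be a sequence of positive integers. There is a normal projective variety $X$ over $k$ with $\cg_m(X)=d_m$ for all $m\geq 2$ if and only if the sequence is non-decreasing and bounded.
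\end{introthm}

The main step is Theorem~\ref{thm:lang}. Given an arbitrary family $\Gamma$ of projective schemes over an affine space $B$, it produces a family $X\to B$ over which a curve of small gonality in $B$ can be lifted only if it can be lifted, up to Frobenius, to $\Gamma$. Conversely, a general point of $\Gamma$ gives a unirational parametrization of the corresponding fiber of $X$. The lift to $\Gamma$ is read off from the tangent direction of the curve, rather than from a map $X\to\Gamma$.

The sequences beginning with $1$ deserve a separate statement.

\begin{introthm}\label{thm:rc}
Let $m\geq 2$ and $d\geq 2$. There is a normal projective variety $X$ over $k$ such that $m$ general points of $X$ lie on an irreducible rational curve, while every irreducible curve through $m+1$ general points has gonality at least $d$. No variety dominating $X$ is a generically finite cover of projective space of degree less than $d$.
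\end{introthm}

This cannot happen in characteristic $0$. There, Koll\'ar, Miyaoka and Mori~\cite{KMM} showed that if two general points lie on a rational curve, then so does any number of general points. In characteristic $p$ their theorem holds for separably rationally connected varieties~\cite[IV.3.9]{Kol}. Rationally connected varieties need not be separably so, as Shioda's unirational Fermat surfaces~\cite{Shi} already show. However, a unirational variety has rational curves through any number of general points, so such examples leave open whether separability is needed for the conclusion. Theorem~\ref{thm:rc} shows that it is, and that no fixed number of points can take the place of two.

Our examples are compactifications of explicit smooth quasi-affine varieties. We do not construct smooth projective models for them; see Remark~\ref{rem:smooth}.

Several ideas in the proof have precedents. Obtaining unirationality from equations that become additive along a ruling goes back to Shioda~\cite{Shi} and Shimada~\cite{Shm}. Constraining curves by a differential equation is Bogomolov's method~\cite{Bog}, which Church~\cite{Chu} has used to obstruct unirationality of surfaces in characteristic $p$. The height comparison in Proposition~\ref{prop:lifting} is a Frobenius analogue of the ruled manifold criterion in control theory~\cite{Rou}, with height playing the part of differential order.

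Notation and conventions: The field $k$ is fixed as in Theorem~\ref{thm:main}. Varieties and curves are integral and of positive dimension. ``General points'' always means independent generic points over an extension of $k$, as in Definition~\ref{defn:cg}, so the statements make sense for $k=\overline{\F}_p$. If $y$ is a vector and $q$ is a power of $p$, then $y^{(q)}$ is the vector of $q^{\mathrm{th}}$ powers of its coordinates.

\section{Gonality and heights}\label{sec:gonality}

In this section $\Omega$ denotes an algebraically closed extension of $k$, and $K$ denotes the function field of a curve over $\Omega$.

\subsection{}
The \defnword{gonality} $\gon(K)$ is the least value of $[K:\Omega(t)]$ for $t\in K\smallsetminus\Omega$. The gonality of a curve is that of its function field. The following facts are standard; compare~\cite[Appendix]{Poo}.

\begin{lemma}\label{lem:gon}
\mbox{}
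\begin{enumerate}
\item If $K'/K$ is a finite extension, then $\gon(K)\leq\gon(K')$.
\item We have $\gon(K^{1/p})=\gon(K)$.
\item A smooth plane curve of degree $\delta+1\geq 2$ has gonality $\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t\in K'$ be non-constant. Choose a place $P$ of $K$ over which $t$ has no pole, and let $\lambda$ be the value of $t$ at some place above $P$. The norm of $t-\lambda$ is non-zero and vanishes at $P$, so it is non-constant. Its polar divisor is bounded by the pushforward of that of $t$. This gives (1).

The $p^{\mathrm{th}}$ power map is an isomorphism $K^{1/p}\to K$ carrying $\Omega$ onto itself, which gives (2).

For (3), projection from a point of the curve has degree $\delta$. A subscheme of length at most $\delta-1$ imposes independent conditions on the forms of degree $\delta-2$, and these cut out the canonical system. By Riemann--Roch, no effective divisor of degree less than $\delta$ moves in a pencil.
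\end{proof}

\begin{defn}\label{defn:cg}
Let $X$ be a variety over $k$, and let $m\geq 2$. A curve $D\subset X_\Omega$ is \defnword{$m$-connecting} if the map
\[
D^m=D\times_\Omega\dots\times_\Omega D\to X\times_k\dots\times_kX=X^m
\]
is dominant. We write $\cg_m(X)$ for the least gonality of an $m$-connecting curve, as $\Omega$ and $D$ vary.
\end{defn}

This number is a birational invariant, and is non-decreasing in $m$. By spreading out, a proper variety satisfies $\cg_2(X)=1$ exactly when it is rationally connected in the sense of~\cite[IV.3.2]{Kol}.

\begin{lemma}\label{lem:cg}
\mbox{}
\begin{enumerate}
\item If $Y\dashrightarrow X$ is dominant, then $\cg_m(X)\leq\cg_m(Y)$.
\item If $C$ is a curve over $k$ and $Y\dashrightarrow C\times\A^a$ is dominant and generically finite of degree $\delta$, then $\cg_m(Y)\leq\delta\cdot\gon(C)$ for all $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
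An $m$-connecting curve in $Y$ meets the domain of the map, and is not contracted, since $m\geq2$. Its image is $m$-connecting, so (1) follows from Lemma~\ref{lem:gon}.

For (2), choose a non-constant $\varphi\in k(C)$. Let $R\subset(C\times\A^a)_\Omega$ be the graph of an $a$-tuple of polynomials in $\varphi$ of degree $m-1$, whose coefficients are algebraically independent over $k$. By Lagrange interpolation, $R$ is $m$-connecting. After shrinking $Y$, we may assume that it is finite flat of degree $\delta$ over an open subset of $C\times\A^a$. Let $D$ be an irreducible component of the preimage of $R$. Then $\gon(D)\leq\delta\cdot\gon(C)$. The closure of the image of $D^m$ in $Y^m$ dominates $(C\times\A^a)^m$, and so is all of $Y^m$ for reasons of dimension.
\end{proof}

\subsection{}\label{subsec:height}
The \defnword{height} of a vector $w=(w_1,\dots,w_a)\in K^a$ is
\[
h(w)=\sum_P\max(0,-\ord_Pw_1,\dots,-\ord_Pw_a),
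\]
where $P$ runs over the places of $K/\Omega$. It is invariant under $\GL_a(\Omega)$, and it lies between $\max_ih(w_i)$ and $\sum_ih(w_i)$. Comparing pole orders at each place, we see that, for any power $q>1$ of $p$,
\begin{equation}\label{eqn:lang height}
h(w^{(q)}-w)=q\cdot h(w).
\end{equation}
The height of a single function is its degree. Thus $h(u^p)=p\cdot h(u)$, and each of $u\pm v$, $uv$ and $u/v$ has height at most $h(u)+h(v)$.

On a curve of bounded gonality, differentiation increases heights by a bounded factor, whatever the genus may be.

\begin{lemma}\label{lem:derivative}
If $\gon(K)\leq d$, then there is a non-zero $\Omega$-derivation $\partial$ of $K$ such that
\[
h(\partial w)\leq 2d\cdot h(w)\quad\text{for all $w\in K$.}
\]
\end{lemma}
\begin{proof}
Let $t\in K$ be non-constant of minimal degree. It is not a $p^{\mathrm{th}}$ power, so $K/\Omega(t)$ is separable, and we can take $\partial=d/dt$.

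Let $w$ be non-constant, and let $F(T,W)$ be the irreducible polynomial over $\Omega$ with $F(t,w)=0$. Then $\deg_WF\leq d$ and $\deg_TF\leq h(w)$. By separability $F_W(t,w)\neq 0$, and
\[
\partial w=-F_T(t,w)/F_W(t,w).
\]
The numerator and the denominator both have poles bounded by the divisor $h(w)\cdot(t)_\infty+d\cdot(w)_\infty$. The degree of their ratio is therefore at most the degree of this divisor, which is at most $2d\cdot h(w)$.
\end{proof}

\section{Bilinear equations}\label{sec:bilinear}

Fix $r,s\geq 1$, and let $B=\A^s_k$, with coordinates $b=(b_1,\dots,b_s)$. Let $\Gamma\subset B\times\PP^r$ be a non-empty closed subscheme. Choose finitely many equations $G_l(b;z)$ for $\Gamma$, each homogeneous in $z=(z_0,\dots,z_r)$ of degree at most $e_0$. Set $e=e_0+rp$.

\subsection{}\label{subsec:forms}
Let $V$ be the dual of the space of forms of degree $e$ in $z$. We write $v(F)$ for the value of $v\in V$ on a form $F$, and we identify $V$ with $\A^n$ using the values on monomials. A non-zero vector $\zeta\in L^{r+1}$, over a field $L\supset k$, gives a non-zero element $\nu(\zeta)\in V(L)$, namely evaluation at $\zeta$. We have $\nu(\zeta)^{(p)}=\nu(\zeta^{(p)})$.

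Let $\beta_1(b;w,v),\dots,\beta_c(b;w,v)$ be the following bilinear forms on $V\times V$, with coefficients in $k[b]$:
\begin{align}
&w(Fz_i)\,v(F'z_j^p)-w(Fz_j)\,v(F'z_i^p);\label{eqn:first}\\
&w(F)\,v\bigl(F'G_l(b;z)\bigr).\label{eqn:second}
\end{align}
Here $i$, $j$ and $l$ take all possible values, and $F$ and $F'$ run over the monomials for which the arguments have degree $e$.

\begin{proposition}\label{prop:bilinear}
Let $L\supset k$ be a field, and let $b\in B(L)$.
\begin{enumerate}
\item If $(b,[\zeta])\in\Gamma(L)$ and $\gamma=\nu(\zeta)$, then $\beta_a(b;\gamma^{(p)},\gamma)=0$ for all $a$.
\item If there are non-zero $w,v\in V(L)$ with $\beta_a(b;w,v)=0$ for all $a$, then $b$ lifts to $\Gamma(L^{1/p})$.
\end{enumerate}
\end{proposition}
\begin{proof}
In the situation of (1), both terms of~\eqref{eqn:first} equal $F(\zeta)^pF'(\zeta)\zeta_i^p\zeta_j^p$, and~\eqref{eqn:second} is a multiple of $G_l(b;\zeta)=0$.

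For (2), choose a monomial $F$ of degree $e-1$ such that the elements $w(Fz_i)$ are not all zero, and write $w(Fz_i)=\zeta_i^p$ with $\zeta_i\in L^{1/p}$. Extend scalars to $L^{1/p}$. By~\eqref{eqn:first}, $v$ vanishes on the degree $e$ part of the ideal $J$ generated by the forms $(\zeta_iz_j-\zeta_jz_i)^p$. By~\eqref{eqn:second}, and since $w\neq0$, it also vanishes on the degree $e$ multiples of each $G_l(b;z)$.

We claim that $(b,[\zeta])$ lies on $\Gamma$. Otherwise, some $G=G_l(b;z)$, of degree $\delta\leq e_0$, is non-zero at $\zeta$. Change linear coordinates so that $\zeta=(1,0,\dots,0)$. Then $J=(z_1^p,\dots,z_r^p)$, and $G$ is a non-zero multiple of a monic polynomial of degree $\delta$ in $z_0$. The quotient of the polynomial ring by $J+(G)$ is thus spanned by monomials of degree at most $\delta-1+r(p-1)$, which is less than $e$. Hence $v=0$, a contradiction.
\end{proof}

\section{Curves on Lang covers}\label{sec:lang}

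We keep the notation of Section~\ref{sec:bilinear}, and set $b_0=1$.

\subsection{}\label{subsec:X}
Write $y=(y_1,\dots,y_n)$ for the coordinates on $V$. Let $\Phi:B\times V\to\A^N$ be the map whose components are
\[
b_l^p\,b_i\,y_j\quad(0\leq i,l\leq s,\ 1\leq j\leq n)\qquad\text{and}\qquad\beta_a(b;y^{(p)},y)\quad(1\leq a\leq c).
\]
In particular, the functions $y_j$ and $b_iy_j$ are among the components.

Given a power $q>1$ of $p$ and a matrix $g\in\GL_N(k)$, set
\[
X=X(q,g)=\bigl\{(b,y,\xi)\in B\times(V\smallsetminus0)\times\A^N:\ \xi^{(q)}-\xi=g\,\Phi(b,y)\bigr\}.
\]
This is the pullback of the Lang isogeny of $\Ga^N$, and so is a finite \'etale cover of $B\times(V\smallsetminus0)$ with group $\F_q^N$. Let $\pi:X\to B$ be the projection, which is smooth and surjective.

The goal of this section is the following result.

\begin{theorem}\label{thm:lang}
Let $d\geq1$, and let $\Sigma$ be a non-empty finite set of points of the scheme $\Gamma$, not necessarily closed. One can choose $q$ and $g$ so that $X$ is a smooth variety with the following properties.
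\begin{enumerate}
\item Let $\Omega\supset k$ be algebraically closed, and let $D\subset X_\Omega$ be a curve of gonality at most $d$, with function field $K$. Then the point of $B(K)$ given by $\pi\vert_D$ lifts to $\Gamma(K^{1/p})$.
\item Let $L\supset k$ be a perfect field, and let $(b,[\zeta])\in\Gamma(L)$ lie over a point of $\Sigma$. Then the fiber $X_b$ is geometrically integral, and there is a dominant rational map $\A^n_L\dashrightarrow X_b$ over $L$.
\end{enumerate}
\end{theorem}

We will first choose $q$ so that (1) holds for every $g$, and then choose $g$ so that (2) holds.

\begin{proposition}\label{prop:lifting}
There is a constant $q_0$, depending only on $p$, $d$, $s$ and the forms $\beta_a$, such that assertion (1) of Theorem~\ref{thm:lang} holds for all $q>q_0$ and all $g$.
\end{proposition}
\begin{proof}
Regard $b$, $y$ and $\xi$ as vectors over $K$, and set $H=h(\xi)$. Since $y\neq0$, the vector $\Phi=\Phi(b,y)$ determines $y$ and $b$. Therefore $\xi$ generates $K$ over $\Omega$, and $H>0$. By~\eqref{eqn:lang height},
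\begin{equation}\label{eqn:large}
h(\Phi)=qH.
\end{equation}
Let $\partial$ be as in Lemma~\ref{lem:derivative}. Differentiating the equation of $X$ gives $g\,\partial\Phi=-\partial\xi$, and so
\begin{equation}\label{eqn:small}
h(\partial\Phi)\leq 2dNH.
\end{equation}
Also $\partial\xi\neq0$, because $\xi$ generates $K$. Hence $\partial b$ and $\partial y$ are not both zero.

Call an element or a vector \emph{small} if its height is at most $CH$, where $C$ depends only on the data in the statement, and not on $q$, $g$ or $D$. The components of $\partial\Phi$ are small by~\eqref{eqn:small}. Smallness is preserved by a bounded number of field operations, by $\partial$, and by extracting $p^{\mathrm{th}}$ roots that exist in $K$. If $b$ and $y$ are small, then so is $\Phi$, and this contradicts~\eqref{eqn:large} once $q$ exceeds the implied constant. We will arrive at this contradiction in two cases, and we take $q_0$ to be the larger of the two constants.

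First, $b$ is always small. Indeed, some $\theta=b_iy_j$ has $\partial\theta\neq0$: if $\partial y\neq0$ we can take $i=0$, and otherwise we choose $i$ and $j$ with $\partial b_i\neq0$ and $y_j\neq0$. For every $l$, the element
\[
b_l^p=\partial(b_l^p\theta)/\partial\theta
\]
is then a ratio of two components of $\partial\Phi$.

Next, suppose that $\partial b_i\neq0$ for some $i$. Then
\[
y_j=\frac{\partial(b_iy_j)-b_i\,\partial y_j}{\partial b_i}
\]
is small for every $j$, a contradiction. So $\partial b=0$, and $v=\partial y$ is non-zero and small.

Since $\partial$ kills $b$ and $y^{(p)}$, the last $c$ components of $\partial\Phi$ are
\[
\beta_a(b;y^{(p)},v)\qquad(1\leq a\leq c).
\]
The linear map $K^n\to K^c$ given by $w\mapsto(\beta_a(b;w,v))_a$ has small matrix entries, and we have just seen that it takes $y^{(p)}$ to a small vector. If it were injective, then Cramer's rule, applied to an invertible $n\times n$ submatrix, would show that $y^{(p)}$ and hence $y$ are small. This is again a contradiction. So the map has a non-zero kernel, and Proposition~\ref{prop:bilinear}(2) provides the lift.
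\end{proof}

\subsection{}\label{subsec:choice of g}
Now fix $q>q_0$. For a field-valued point $(b,[\zeta])$ of $\Gamma$, with $\gamma=\nu(\zeta)$, consider the condition
\begin{equation}\label{eqn:independent}
\lambda\cdot g\,\Phi(b,\gamma)\neq0\quad\text{for all $\lambda\in\F_q^N\smallsetminus0$.}
\end{equation}
By Proposition~\ref{prop:bilinear}(1), the last $c$ components of $\Phi(b,\gamma)$ vanish, and the others are linear in $\gamma$. So the condition depends only on the underlying point of $\Gamma$.

Since $\Phi(b,\gamma)\neq0$, each expression in~\eqref{eqn:independent} is a non-zero linear form in the entries of $g$, with coefficients in an extension of $k$. As $k$ is infinite, we can choose $g\in\GL_N(k)$ so that~\eqref{eqn:independent} holds at every point of $\Sigma$.

\begin{proposition}\label{prop:unirational}
Let $L\supset k$ be perfect, and let $(b,[\zeta])\in\Gamma(L)$ satisfy~\eqref{eqn:independent}. Then $X_b$ is geometrically integral, and there is a dominant rational map $\A^n_L\dashrightarrow X_b$.
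\end{proposition}
\begin{proof}
Choose a linear complement $V'$ to the line $L\gamma$ in $V_L$. Let $y$ be the generic point of $V'$, and let $L'$ be the perfect closure of $L(V')$. We restrict the cover $X_b\to V_L\smallsetminus0$ to the line $\tau\mapsto y+\tau\gamma$ over $L'$.

By Proposition~\ref{prop:bilinear}(1), the terms in $\tau^{p+1}$ drop out, and
\[
\Phi(b,y+\tau\gamma)=\Phi(b,y)+\tau A(y)+\tau^pA'(y),
\]
where
\[
A(y)=\bigl(b_l^pb_i\gamma_j\,;\ \beta_a(b;y^{(p)},\gamma)\bigr),\qquad A'(y)=\bigl(0\,;\ \beta_a(b;\gamma^{(p)},y)\bigr).
\]
These are polynomials in $y$, with $A(0)=\Phi(b,\gamma)$ and $A'(0)=0$. The restricted cover $Y$ is therefore a torsor under the subgroup
\[
U=\bigl\{(\tau,\xi):\ \xi^{(q)}-\xi=g\,(\tau A(y)+\tau^pA'(y))\bigr\}\subset\mathbb{G}_{a,L'}^{N+1}.
\]
This group is unipotent. It is an \'etale $\F_q^N$-cover of the $\tau$-line, and so is smooth of dimension one.

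We claim that $U$ is geometrically connected. If not, the geometric monodromy of this cover is killed by a non-trivial character $x\mapsto\Tr_{\F_q/\F_p}(\lambda\cdot x)$ of $\F_q^N$. The quotient cover attached to this character is
\[
u^p-u=\alpha\tau+\alpha'\tau^p,\qquad\text{where }\alpha=\lambda\cdot gA(y),\quad\alpha'=\lambda\cdot gA'(y).
\]
It must then have a section over $\overline{L'}$. Such a section is a polynomial in $\tau$ of degree at most one, and comparing coefficients gives $\alpha^p+\alpha'=0$. But $\alpha^p+\alpha'$ is a polynomial function on $V'$ whose constant term is $(\lambda\cdot g\,\Phi(b,\gamma))^p\neq0$. This proves the claim.

It follows that $Y$ is geometrically connected, and hence so is the cover $X_b$ of $V_L\smallsetminus0$. Being smooth, $X_b$ is geometrically integral.

A smooth connected unipotent group of dimension one over a perfect field is isomorphic to $\Ga$~\cite[15.5]{Bor}, and $\Ga$-torsors over a field are trivial. So $Y\simeq\A^1_{L'}$. This isomorphism is defined over $L(V')^{1/p^f}$ for some $f$. As $L$ is perfect, that field is purely transcendental over $L$, of transcendence degree $n-1$. Since $Y$ is a base change of the generic fiber of $X_b\to V_L/L\gamma$, we obtain the required dominant map.
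\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lang}]
Choose $q$ and $g$ as in~\eqref{subsec:choice of g}. The two assertions follow from Propositions~\ref{prop:lifting} and~\ref{prop:unirational}. Since $\Sigma$ is non-empty, the finite \'etale cover $X\to B\times(V\smallsetminus0)$ has a connected pullback, and so $X$ is connected. It is therefore a smooth variety.
\end{proof}

\section{Varieties with prescribed connecting gonalities}\label{sec:main}

Let $(d_m)_{m\geq2}$ be a bounded non-decreasing sequence of positive integers. Let $d$ be its eventual value, and choose $M\geq2$ such that $d_m=d$ for $m>M$. Set $d_\infty=d$ and $I=\{2,\dots,M,\infty\}$.

\subsection{}\label{subsec:Gamma}
For each $j\in I$, choose a smooth plane curve $C_j$ of degree $d_j+1$ over $k$, and a non-constant morphism $\varphi_j:C_j\to\PP^1$. Choose also a smooth plane curve $E$ of degree $d+2$. By Lemma~\ref{lem:gon}, these curves have gonality $d_j$ and $d+1$, respectively, over every algebraically closed extension of $k$.

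For finite $j$, a non-constant morphism $E\to\PP^1$ induces a finite surjective morphism
\[
(a_0:\dots:a_j):E^j\to(\PP^1)^j\to\operatorname{Sym}^j\PP^1=\PP^j.
\]
Take $B=\A^2$, and let $\Gamma_j\subset B\times E^j\times C_j$ be the closed subscheme of triples $(b,x,u)$ such that
\begin{equation}\label{eqn:incidence}
\sum_{i=0}^{j-1}a_i(x)\,b_1^i+a_j(x)\,b_2=0\qquad\text{and}\qquad\varphi_j(u)=b_1.
\end{equation}
Let $\Gamma_\infty\subset B\times C_\infty$ be defined by the single condition $\varphi_\infty(u)=b_1$. Embedding the disjoint union of $C_\infty$ and the varieties $E^j\times C_j$ in a projective space, we can view
\[
\Gamma=\coprod_{j\in I}\Gamma_j
\]
as a closed subscheme of $B\times\PP^r$.

\subsection{}\label{subsec:Sigma}
For finite $j$, let $k_j$ be an algebraic closure of $k(E^j)$, and let $x\in E^j(k_j)$ be the generic point. The first equation in~\eqref{eqn:incidence} then defines a curve $\Lambda_j\subset B_{k_j}$. It is the graph $b_2=P_j(b_1)$ of a polynomial of degree $j-1$ whose coefficients are algebraically independent over $k$.

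Let $u$ be the generic point of $C_{j,k_j}$. Setting $b_1=\varphi_j(u)$ and $b_2=P_j(b_1)$ gives a point
\[
\eta_j=(b,x,u)\in\Gamma_j\bigl(k_j(C_j)\bigr),
\]
for which $b$ lies over the generic point of $\Lambda_j$. Let $\eta_\infty$ be the generic point of $\Gamma_\infty$; its residue field is $k(C_\infty)(b_2)$.

Let $\pi:X\to B$ be given by Theorem~\ref{thm:lang}, applied to $\Gamma$, the integer $d$, and the set $\Sigma$ of points underlying the $\eta_j$ for $j\in I$.

\begin{proposition}\label{prop:upper}
We have $\cg_m(X)\leq d_m$ for all $m\geq2$.
\end{proposition}
\begin{proof}
Apply Theorem~\ref{thm:lang}(2) to $\eta_\infty$, over the perfect closure of $k(C_\infty)(b_2)$. The resulting parametrization is defined over $k(C_\infty)^{1/p^f}(b_2^{1/p^f})$ for some $f$. So $X$ is dominated by $C'\times\A^{n+1}$, where $C'$ is the curve with function field $k(C_\infty)^{1/p^f}$. By Lemmas~\ref{lem:gon} and~\ref{lem:cg}, we get $\cg_m(X)\leq d$ for all $m$. This settles the case $m>M$.

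Now let $m\leq M$, and set $X'=X\times_B\Lambda_m$. This is smooth over $\Lambda_m$. By Theorem~\ref{thm:lang}(2), applied to $\eta_m$, its generic fiber is geometrically integral, so $X'$ is a variety over $k_m$. Moreover, as above, $X'$ is dominated by $C'\times\A^n$, where now $C'$ is the curve over $k_m$ with function field $k_m(C_m)^{1/p^f}$, for some $f$. This curve has gonality $d_m$. By Lemma~\ref{lem:cg}, applied over $k_m$, there is a curve $D\subset X'_\Omega$ of gonality at most $d_m$ such that $D^m\to(X')^m$ is dominant. Here $\Omega\supset k_m$, and the latter product is taken over $k_m$.

By Lagrange interpolation, the image of $\Lambda_m^m\to B^m$ contains the generic point of $B^m$. The generic point of $X^m$ lies over this point, and so belongs to the image of
\[
(X')^m=X^m\times_{B^m}\Lambda_m^m.
\]
Therefore $D$ is also $m$-connecting as a curve in $X_\Omega$.
\end{proof}

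\begin{proposition}\label{prop:lower}
We have $\cg_m(X)\geq d_m$ for all $m\geq2$.
\end{proposition}
\begin{proof}
Let $D\subset X_\Omega$ be an $m$-connecting curve with function field $K$. We must show that $\gon(K)\geq d_m$, and may assume that $\gon(K)\leq d$. By Theorem~\ref{thm:lang}(1), the point $b\in B(K)$ lifts to $\Gamma_j(K^{1/p})$ for some $j\in I$.

The function $b_1$ is non-constant on $D$, since $D^2$ dominates $B^2$. So the point $u\in C_j(K^{1/p})$ is non-constant, and Lemma~\ref{lem:gon} gives
\[
\gon(K)=\gon(K^{1/p})\geq d_j.
\]
It remains to see that $j\geq m$.

Suppose that $j<m$. As $\gon(E_\Omega)>d\geq\gon(K^{1/p})$, every point of $E(K^{1/p})$ is constant. Hence $x\in E^j(\Omega)$, and~\eqref{eqn:incidence} is a non-trivial $\Omega$-linear relation among the restrictions to $D$ of the $j+1$ functions
\[
1,\ b_1,\ \dots,\ b_1^{j-1},\ b_2.
\]
The determinant of the values of these functions at the first $j+1$ of $m$ points therefore vanishes on $D^m$. It does not vanish identically on $X^m$, because the functions are linearly independent over $k$. This contradicts the assumption that $D$ is $m$-connecting.
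\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sequence $\cg_m(X)$ is non-decreasing. It is bounded by Lemma~\ref{lem:cg}(2), since every variety admits a dominant, generically finite rational map to an affine space. Conversely, given a bounded non-decreasing sequence, Propositions~\ref{prop:upper} and~\ref{prop:lower} show that any normal projective model of the variety of~\eqref{subsec:Sigma} has the required invariants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rc}]
Apply Theorem~\ref{thm:main} to the sequence with $d_i=1$ for $i\leq m$ and $d_i=d$ for $i>m$. If $Y$ dominates $X$ and is a generically finite cover of projective space of degree $\delta$, then Lemma~\ref{lem:cg} gives
\[
d=\cg_{m+1}(X)\leq\cg_{m+1}(Y)\leq\delta.\qedhere
\]
\end{proof}

\begin{remark}
Over $\mathbb{C}$, the eventual value of $\cg_m(X)$ is the least $\delta$ such that $X$ is dominated by a cover of degree $\delta$ of a rationally connected variety~\cite[Corollary D]{CLM}. For the varieties of Theorem~\ref{thm:rc}, the first number is $d$ and the second is $1$. So this description also fails in characteristic $p$.
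\end{remark}

\begin{remark}\label{rem:smooth}
All the properties considered here are birational, and so they pass to any resolution of singularities of our examples. The cover in~\eqref{subsec:X} is wildly ramified at infinity, and we have not resolved its compactification. The dimension of the examples depends on $p$ and on the sequence. We do not know whether, in a fixed dimension, the integer $m$ of Theorem~\ref{thm:rc} can be arbitrarily large.
\end{remark}

\begin{thebibliography}{BDELU17}

\bibitem[BDELU17]{BDELU}
F.~Bastianelli, P.~De~Poi, L.~Ein, R.~Lazarsfeld and B.~Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017).

\bibitem[Bog77]{Bog}
F.~Bogomolov, \emph{Families of curves on a surface of general type}, Dokl. Akad. Nauk SSSR \textbf{236} (1977).

\bibitem[Bor91]{Bor}
A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Graduate Texts in Mathematics 126, Springer, 1991.

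\bibitem[CLM26]{CLM}
N.~Chen, R.~Lazarsfeld and F.~Moretti, \emph{Connecting families of curves}, arXiv:2609.20716.

\bibitem[Chu25]{Chu}
B.~Church, \emph{Obstructions to unirationality for product-quotient surfaces over $\overline{\mathbb{F}}_p$}, arXiv:2508.14876.

\bibitem[Kol96]{Kol}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergebnisse der Mathematik und ihrer Grenzgebiete 32, Springer, 1996.

\bibitem[KMM92]{KMM}
J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. \textbf{1} (1992).

\bibitem[Poo07]{Poo}
B.~Poonen, \emph{Gonality of modular curves in characteristic $p$}, Math. Res. Lett. \textbf{14} (2007).

\bibitem[Rou95]{Rou}
P.~Rouchon, \emph{Necessary condition and genericity of dynamic feedback linearization}, J. Math. Systems Estim. Control \textbf{5} (1995).

\bibitem[Shi92]{Shm}
I.~Shimada, \emph{Unirationality of certain complete intersections in positive characteristics}, Tohoku Math. J. \textbf{44} (1992).

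\bibitem[Shi74]{Shi}
T.~Shioda, \emph{An example of unirational surfaces in characteristic $p$}, Math. Ann. \textbf{211} (1974).

\end{thebibliography}

\end{document}
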